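\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}
\title{\textbf{Scaling of Components in Geometric Random Graphs\\ beyond the Erd\H{o}s--R\'enyi Class: the $\eps$-Expansion}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two vertices of $\Z^d$, or of the discrete torus, are joined independently with a probability that decays like the power $-\alpha$ of their distance. Mean-field critical behaviour is expected to end at $\alpha=4d/3$.

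We take $1\le d\le5$, a sufficiently spread-out kernel, and $\alpha=(4d+\eps)/3$ with $\eps>0$ small. We prove that the upper and lower critical exponents of the susceptibility on $\Z^d$ both equal $1+3\eps/(4d)+O(\eps^{1+\omega})$, where $\omega>0$. This is the first-order $\eps$-expansion predicted by the renormalization group. On the torus with $n$ vertices, the Erd\H{o}s--R\'enyi scale $n^{2/3}$ of the largest component becomes $n^{2/3+\eps/(6d)}$. The width $n^{-1/3}$ of the critical window, measured on its subcritical side, becomes $n^{-1/3-\eps/(12d)+O(\eps^{1+\omega})}$.
\end{abstract}

\noindent{\it MSC-class: 60K35, 05C80, 82B27, 82B28.}

\section{Introduction}
\subsection{The Model and Main Result}

Fix $1\le d\le5$. Let $V_N=(\Z/N\Z)^d$ be the discrete torus, with $n=N^d$ vertices, whose points we represent in $(-N/2,N/2]^d$. Let $\psi:\mathbb R^d\to[0,\infty)$ be a Lipschitz function which is even in each coordinate, vanishes outside $[-1,1]^d$, and satisfies $\psi(0)>0$ and $\int\psi=1$. For $\sigma>0$ and $R\ge1$ put
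\begin{equation}\label{J}
J(x)=\sigma R^{\sigma}\int_R^\infty\psi(x/r)\,r^{-d-\sigma-1}\,dr .
\end{equation}
For example, if $\rho$ is the $\ell^1$ norm and $\psi$ is proportional to $(1-\rho)_+$, then $J(x)$ is a constant multiple of $\rho(x)^{-\alpha}$ for all $\rho(x)\ge R$, where
\[
\alpha=d+\sigma .
\]

In the graph $G_N^\beta$ on $V_N$, different vertices $x,z$ are joined independently with probability
\[
p(x,z)=1-e^{-\beta J(x-z)} .
\]
The same formula defines a graph $G_\infty^\beta$ on $\Z^d$. Write $K$ for the component of the origin. The susceptibility $\E|K|$ is denoted by $\chi_N(\beta)$ on the torus and by $\chi_\infty(\beta)$ on $\Z^d$. The critical value $\beta_c$ for the existence of an infinite component satisfies $\beta_c=\sup\{\beta:\chi_\infty(\beta)<\infty\}$ \cite{AB}, and $\chi_\infty(\beta)\to\infty$ as $\beta\uparrow\beta_c$ \cite{AN}.

Goriachkin and Turova \cite{GT} studied the kernel $\rho^{-\alpha}$, suitably normalized, for $d=2$ and $\alpha=1$. They proved that the critical components have the Erd\H{o}s--R\'enyi scaling limit of Aldous \cite{Aldous}, and asked how the picture changes as $\alpha$ grows. The boundary of the Erd\H{o}s--R\'enyi class is expected at $\alpha=4d/3$, that is, at $\sigma=d/3$. We determine the critical exponents just beyond this boundary. From now on
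\[
\eps=3\sigma-d>0,\qquad\text{so that}\qquad\alpha=\frac{4d+\eps}{3}.
\]

\begin{Th}\label{T1}
There are positive constants $R_0,\eps_0,\omega,C_0$, depending only on $d$ and $\psi$, such that the following holds for $R\ge R_0$ and $0<\eps\le\eps_0$. Put
\[
\vartheta_-=\frac\eps4,\qquad\vartheta_+=\frac\eps4+C_0\eps^{1+\omega},\qquad
\gamma_\pm=\frac{\sigma}{\sigma-\vartheta_\pm}=1+\frac{3\eps}{4d}+O(\eps^{1+\omega}).
\]
Then $3/4<\beta_c\le11/10$, and for $3/4\le\beta<\beta_c$
\begin{equation}\label{main}
c_*(\beta_c-\beta)^{-\gamma_-}\le\chi_\infty(\beta)\le C_*(\beta_c-\beta)^{-\gamma_+}.
\end{equation}
Moreover,
\begin{equation}\label{gap}
c_*\,\chi_\infty(\beta)^{3-\eps/(2\sigma)}\le\E|K|^2\le C_*\,\chi_\infty(\beta)^{3-\eps/(2\sigma)} .
\end{equation}
The positive constants $c_*,C_*$ depend on $d,\psi,R,\eps$ only.
\end{Th}

On the torus we locate the critical window by means of the susceptibility, as in \cite{BCHSS}, with $N^\sigma$ in place of $n^{1/3}$. For large $N$ define $\beta_N$ by
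\begin{equation}\label{betaN}
\chi_N(\beta_N)=\tfrac14\,(N/4R)^\sigma .
\end{equation}

\begin{Th}\label{T2}
Under the assumptions of Theorem \ref{T1}, $\beta_N\to\beta_c$ as $N\to\infty$. Let $0\le b_N\le\beta_N$, and let $\mathcal C_1$ be the size of the largest component of $G_N^{\beta_N-b_N}$.

{\rm(i)} If $b_NN^{\sigma-\vartheta_-}$ is bounded, then $\mathcal C_1/N^{(d+\sigma)/2}$ and its reciprocal are tight.

{\rm(ii)} If $b_NN^{\sigma-\vartheta_+}\to\infty$, then $\mathcal C_1/N^{(d+\sigma)/2}\to0$ in probability.
\end{Th}

In terms of the number of vertices,
\[
N^{(d+\sigma)/2}=n^{\frac23+\frac{\eps}{6d}},\qquad
N^{-(\sigma-\vartheta_\pm)}=n^{-\frac13-\frac{\eps}{12d}+O(\eps^{1+\omega})}.
\]
Thus the critical components are polynomially larger than in the Erd\H{o}s--R\'enyi graph, and a decrease of $\beta$ by $n^{-1/3}$ already leaves the window. In the usual notation for critical exponents, the two theorems give
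\[
\gamma=1+\frac{3\eps}{4d}+O(\eps^{1+\omega}),\qquad
\frac1\nu=\sigma-\frac\eps4+O(\eps^{1+\omega}),\qquad
\Delta=2+O(\eps^{1+\omega}).
\]
Here $\nu$ is the finite-size scaling exponent, $\Delta$ is the exponent of $\E|K|^2/\E|K|$, and each formula holds for the upper and for the lower exponent.

\subsection{Related works and open questions}

Much is known on the mean-field side. After \cite{GT}, Chatterjee, Maniyar and Sen \cite{CMS} obtained the Erd\H{o}s--R\'enyi limit on the torus for $\alpha<5d/6$, including the metric structure. Blanc-Renaudie and Nachmias \cite{BN} obtained Aldous' limit for finite-range percolation on tori of high dimension. For spread-out kernels with $0<\sigma<d/3$ the lace expansion gives $\gamma=1$ \cite{HHS}.

Beyond the boundary, exponents such as $\gamma$ and $\nu$ are not expected to have closed forms. Field theory predicts them as series in $\eps$, see \cite{PL,TG,JOWH}, and our formulas agree with the first order of these series. For long-range $O(n)$ spin models and weakly self-avoiding walk, Slade \cite{Slade} proved the corresponding expansion by a renormalization group analysis of a functional integral. We know of no earlier proof for percolation.

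The closest work is that of Hutchcroft \cite{Hh,H1,H2,H3}. He found the logarithmic corrections at $\sigma=d/3$. In a range of parameters which includes $d\le2$ and $d/3<\sigma<1$, he also proved that the critical cluster size has tail exponent $1/\delta=(d-\sigma)/(d+\sigma)$. The scale $N^{(d+\sigma)/2}$ in Theorem \ref{T2} is the one that corresponds to this value. Combined with Newman's inequality $\gamma\ge2(1-1/\delta)$ \cite{Newman} and the inequality $\gamma\le\delta-1$ of \cite{H0}, it gives in that range
\[
1+\frac{3\eps}{4d}+O(\eps^2)\le\gamma\le1+\frac{3\eps}{2d}+O(\eps^2).
\]
The main new assertion of Theorem \ref{T1} is therefore the upper bound in \eqref{main}. It determines the coefficient of $\eps$ and shows that Newman's inequality is sharp to first order. Our proof covers all $d\le5$ and does not use the results of these papers.

Several of our ideas come from earlier work. Adding the edges in order of their length, and studying the resulting differential equations for the moments of the cluster size, is Hutchcroft's method. The second-order correction to the second moment is the mechanism behind the logarithms in \cite{Hh,H3}. The lower bound in \eqref{main} uses Newman's Cauchy--Schwarz argument. Treating the clusters of an earlier time as the vertices of a new random graph is familiar from \cite{BBSW,BN}. The main additional step is a second-order analysis of a \emph{pair} of adjacent, disjoint clusters, uniformly over infinitely many scales on which the interaction between clusters does not tend to zero.

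We do not prove that the upper and lower exponents coincide, and we do not construct a scaling limit to replace that of Aldous. The supercritical side of the window and the case of small $R$ are not treated either.

\section{Proofs}
\subsection{Plan of the proof.}

All estimates are made on the torus, uniformly in $N$. In Section \ref{Sbasic} we build $G_N^\beta$ by a process which adds edges of length about $r=Re^t$ at time $t$. We follow three quantities. The first, $v$, is a normalized second moment of the cluster size. The second, $Z$, measures how likely two adjacent clusters are to avoid each other, and so governs $\chi_N'(\beta)$. The third, $u$, is a coupling constant: a ball of radius $r$ meets about $1/u$ of the clusters which carry the susceptibility.

Section \ref{Seq} derives exact equations and states Lemmas \ref{first} and \ref{second}. Up to smaller errors, these lemmas say that
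\[
\dot v/v=-6I_4,\qquad\dot Z/Z\ge-3I_4,
\]
with the \emph{same} quantity $I_4$, which is of order $u$. The first relation keeps $u$ of order $\eps$ and forces $v$ to decay like $e^{-\eps t/2}$. The second then shows that $Z$ decays no faster than about $e^{-\eps t/4}$. Sections \ref{Sflow} and \ref{Sthm} deduce the theorems in this way.

Section \ref{Sdef} collects three inequalities for the effect of deleting a cluster, and Section \ref{Sfirst} proves Lemma \ref{first}. Sections \ref{Sbr} and \ref{Smom} compare the clusters with a branching process. Section \ref{Ssecond} proves Lemma \ref{second}.

\subsection{Basic properties of $G_N^\beta$.}\label{Sbasic}

We assume $0<\eps\le1/10$, so that $1/3<\sigma\le1.7$. We also assume that $3/4\le\beta\le11/10$, that $R$ is large and that $N>4R$. Constants $c,C$, and those in $O(\cdot)$, depend only on $d$ and $\psi$. Constants $c_*,C_*$, and those in $\asymp$, may also depend on $R$ and $\eps$.

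An even function on $V_N$ is identified with its convolution matrix, and inequalities between matrices are entrywise. For $k\in(2\pi/N)\Z^d$ let $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$, and let $|k|$ be the maximum norm. A set is identified with its indicator.

For $t\ge0$ put
\[
r=r_t=Re^t,\qquad\lambda_t(x)=\beta\sigma e^{-\sigma t}r^{-d}\psi(x/r),\qquad\ell_t=\sum_{x\in V_N}\lambda_t(x).
\]
Starting from the empty graph, add edges between $a$ and $b$ at the points of a Poisson process of rate $\lambda_t(a-b)$, independently for different pairs. Since $\int_0^\infty\lambda_t\,dt=\beta J$, the graph at time $\infty$ is $G_N^\beta$. Define $t_N$ by $r_{t_N}=N/4$. For $t\le t_N$,
\begin{equation}\label{ell}
\ell_t=\beta\sigma e^{-\sigma t}\bigl(1+O(1/R)\bigr),\qquad0\le1-\hat\lambda_t(k)/\ell_t\le Cr^2|k|^2 .
\end{equation}
The upper bound on $\ell_t$ holds for all $t$. We usually omit the index $t$, and a dot denotes $d/dt$.

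We use the Harris inequality and the BK inequality \cite{Grimmett}, and the following Markov property. For $S\subset V_N$ let $B^S(b)$ be the cluster of $b$ in the graph with $S$ deleted; it is empty if $b\in S$.

\smallskip
\noindent(M)\ \emph{Given the clusters of some specified vertices, with union $S$, the graph on $V_N\setminus S$ has its original law. The set $B^S(b)$ is stochastically dominated by the unrestricted cluster $K(b)$ of $b$.}
\smallskip

Let $\tau(x,z)=\PP(x\leftrightarrow z)$, $K=K(0)$ and $m_p=\E|K|^p$. By (M),
\begin{equation}\label{tau}
\dot\tau\le\tau\lambda\tau .
\end{equation}
Define
\[
\chi=m_1,\qquad M=\frac{m_2}{\chi},\qquad\mu_p=\frac{m_p}{\chi M^{p-1}},\qquad g(k)=\frac{\hat\tau(k)}{\chi},
\]
\[
q=\ell\chi,\qquad y=\beta\sigma e^{-\sigma t}\chi,\qquad v=\frac{m_2}{\chi^3},\qquad u=\frac{M^2}{\chi r^d}.
\]
Note that $\mu_1=\mu_2=1$ and, by Jensen's inequality, $\mu_3\le\mu_4$.

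Next fix a unit vector $e$, and let $K_1=K(0)$, $K_2=K(e)$. Write $\E^*[\,\cdot\,]=\E[\,\cdot\,;K_1\ne K_2]$ and
\[
D=\E^*\bigl[|K_1||K_2|\bigr],\qquad Z=D/\chi^2 .
\]
At time $0$ the quantities $\chi,M,\mu_p,v,D,Z$ all equal $1$, while $y=\beta\sigma$ and $u=R^{-d}$.

\begin{Def}
Let $u_0>0$ be a small constant, chosen below. A time $t\le t_N$ is \emph{regular} if $\sigma/2\le y\le11\sigma/10$ and $u\le u_0$ throughout $[0,t]$.
\end{Def}

At regular times
\begin{equation}\label{reg}
\tfrac17\le q\le1.9,\qquad ce^{\sigma t}\le\chi\le Ce^{\sigma t},\qquad M^2\|\lambda\|_\infty\le Cu .
\end{equation}
We assume $d\le5$ so that $q$ stays below $2$.

\subsection{Evolution equations.}\label{Seq}

For $S\subset V_N$ define the \emph{deficit}
\[
H^S(x,z)=\PP\bigl(x\leftrightarrow z,\text{ but }z\notin B^S(x)\bigr).
\]
Let $H^S\one$ be the vector of its row sums and $|H^S|$ the sum of all its entries. Then $\E|B^S(b)|=\chi-(H^S\one)(b)$.

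The number $nm_p$ is the mean of the sum of the $(p+1)$-st powers of all cluster sizes. Summing over the possible mergers gives
\begin{equation}\label{mp}
\dot m_p=\frac12\sum_{j=1}^p\binom{p+1}{j}\sum_b\lambda(b)\,\E\bigl[|K|^j|K(b)|^{p+1-j};\,b\notin K\bigr].
\end{equation}
For $p=1,2$, condition on $K$ and use translation invariance to move the root to a uniformly chosen vertex of $K$. This yields
\begin{equation}\label{eq12}
\frac{\dot\chi}{\chi}=q-L_1,\qquad\frac{\dot m_2}{m_2}=3q-3L_2,\qquad L_p=\frac1{m_p}\sum_x\lambda(x)\rho_p(x),
\end{equation}
where
\[
\rho_p(x)=\E\Bigl[|K|^{p-1}\sum_{a\in K}(H^K\one)(a-x)\Bigr].
\]

For the pair, put $S=K_1\cup K_2$. An edge from $K_i$ to $b\notin S$ attaches $B^S(b)$ to $K_i$, while an edge between $K_1$ and $K_2$ destroys the pair. Hence
\begin{equation}\label{eqD}
\frac{\dot D}{D}=2q-L_*,\qquad L_*=\frac1D\sum_x\lambda(x)\rho_*(x),
\end{equation}
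where
\begin{align*}
\rho_*(x)=\E^*\Bigl[&\,|K_2|\sum_{a\in K_1}(H^S\one)(a-x)+|K_1|\sum_{a\in K_2}(H^S\one)(a-x)\\
&+|K_1||K_2|\sum_{a\in K_1}\one_{K_2}(a-x)\Bigr].
\end{align*}
The three loss terms $L_1,L_2,L_*$ are nonnegative, and
\begin{equation}\label{e:vZ}
\dot v/v=3L_1-3L_2,\qquad\dot Z/Z=2L_1-L_*,\qquad\dot M/M=2q+L_1-3L_2 .
\end{equation}

We shall express the loss terms through
\[
I_j=M^2\sum_x\lambda(x)\,(\tau/\chi)^{*j}(x),\qquad j=3,4 .
\]
Let $\xi_k(B)=\sum_{x\in B}|e^{ik\cdot x}-1|$.

\begin{Lemma}\label{first}
If $u_0$ is small enough, the following hold at every regular time $t$, with constants independent of $u_0$.

{\rm(a)} $L_1+L_2+L_*\le Cu$.

{\rm(b)} $\mu_p\le C$ for $p\le12$. Also, for $1\le p,p'\le8$,
\[
\E^*\bigl[|K_1|^p|K_2|^{p'}\bigr]\le CDM^{p+p'-2},\qquad\E^*\bigl[|K_1||K_2||H^{K_1\cup K_2}|\bigr]\le CDM^2 .
\]

{\rm(c)} $|\mu_3-3|+|\mu_4-15|\le C\bigl(e^{-T/8}+\sup_{[t-T,t]}u\bigr)$ for $0\le T\le t$.

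{\rm(d)} $1-g(k)\le Cr^2|k|^2$, and
\[
\E\,\xi_k(K)\le C\chi r|k|,\qquad\E^*\bigl[|K_2|\xi_k(K_1)+|K_1|\xi_k(K_2)\bigr]\le CDr|k| .
\]

{\rm(e)} $I_3\le Cu$ and $cu\le I_4\le Cu$.
\end{Lemma}

\begin{Lemma}\label{second}
There is $\omega\in(0,1)$, depending only on $d$ and $\psi$, such that at every regular time
\[
|L_1-I_3|\le\mathcal R,\qquad|L_2-I_3-2I_4|\le\mathcal R,\qquad L_*\le2I_3+3I_4+\mathcal R,
\]
where $\mathcal R=Cu(u^\omega+e^{-\omega t})$.
\end{Lemma}

The terms $I_3$ cancel in \eqref{e:vZ}, and we obtain
\begin{equation}\label{key}
\Bigl|\frac{\dot v}{v}+6I_4\Bigr|\le6\mathcal R,\qquad\frac{d}{dt}\log\frac{Z^2}{v}\ge-6\mathcal R .
\end{equation}

\subsection{Flow of the coupling constant.}\label{Sflow}

\begin{Prop}\label{flow}
The constants $u_0,R_0,\eps_0,C_0$ can be chosen so that the following holds for $R\ge R_0$ and $\eps\le\eps_0$. If $t\le t_N$ and $\sigma/2\le y\le11\sigma/10$ on $[0,t]$, then $t$ is regular, and
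\[
v\asymp e^{-\eps t/2},\qquad Z\ge c_*e^{-\vartheta_+t}.
\]
\end{Prop}

\begin{proof}
Put $w=v^2e^{\eps t}R^{-d}$. Then $u=(y/\beta\sigma)^3w$, so $w/11\le u\le4w$. Also $w_0=R^{-d}$ and $\dot w/w=\eps+2\dot v/v$.

By \eqref{key} and Lemma \ref{first}(e), we can choose $u_0$ and a constant $T_1$ such that
\begin{equation}\label{logistic}
\eps-Cw\le\dot w/w\le\eps-cw
\end{equation}
at all regular times after $T_1$. At earlier regular times $|\dot w/w|\le C$. Thus, at all regular times,
\[
c\min(R^{-d},\eps)\le w\le C\max(R^{-d},\eps).
\]
For large $R_0$ and small $\eps_0$ this gives $u\le u_0/2$. By continuity, regularity cannot be lost through the condition on $u$. The bounds on $w$ also give $v\asymp e^{-\eps t/2}$.

By \eqref{logistic} there is $t_1=t_1(R,\eps)$ such that $u\le C\eps$ and $e^{-t}\le\eps$ at regular times after $t_1$. At these times $\mathcal R\le C\eps^{1+\omega}$, and before $t_1$ we have $\mathcal R\le C$. Integration of \eqref{key} gives $Z^2\ge c_*\,v\,e^{-C\eps^{1+\omega}t}$, which proves the bound on $Z$.
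\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}.}\label{Sthm}

\begin{Prop}\label{diff}
For large $N$ we have $3/4<\beta_N\le11/10$. For $3/4\le\beta\le\beta_N$, in the graph $G_N^\beta$,
\begin{equation}\label{e:diff}
c_*\chi_N^{\,2-\vartheta_+/\sigma}\le\chi_N'(\beta)\le C_*\chi_N^{\,2-\vartheta_-/\sigma},\qquad\E|K|^2\asymp\chi_N^{\,3-\eps/(2\sigma)} .
\end{equation}
\end{Prop}

\begin{proof}
\emph{The time at which the flow becomes subcritical.} By \eqref{eq12}, $\dot y/y=q-\sigma-L_1$, and $q=y(1+O(1/R))$ for $t\le t_N$. With $u_0$ small and $R$ large this has two consequences. Once $y\le0.9\sigma$, it decreases until time $t_N$. At a regular time with $y=1.1\sigma$, we have $\dot y>0$.

Let $\beta^*\in[3/4,11/10]$ be the largest $\beta$ for which $y\le1.1\sigma$ on $[0,t_N]$. At $\beta^*$ the value $1.1\sigma$ is attained at some time. Before that time $y$ exceeds $0.9\sigma$, so the time is regular by Proposition \ref{flow}. It must equal $t_N$, since otherwise $y$ would cross $1.1\sigma$. Hence $\chi_N(\beta^*)\ge(N/4R)^\sigma$, and $\beta_N<\beta^*$. Comparison with a branching process gives $\chi_N(3/4)\le5$, so $\beta_N>3/4$ for large $N$.

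Now let $3/4\le\beta\le\beta_N$. Then $y\le1.1\sigma$ on $[0,t_N]$, and $y_{t_N}<\sigma/2$ by \eqref{betaN}. Therefore the first time $t_*$ at which $y=\sigma/2$ is smaller than $t_N$ and is regular.

\emph{The remaining edges.} Let $\Lambda=\int_{t_*}^\infty\lambda_t\,dt$. Then $\hat\Lambda(0)\chi_{t_*}\le2/3$. The inequalities $\dot\chi\le\ell\chi^2$ and $\dot m_2\le3\ell\chi m_2$ show that $\chi$ and $m_2$ grow by at most a constant factor after $t_*$. By Proposition \ref{flow},
\begin{equation}\label{final}
\chi_N\asymp e^{\sigma t_*},\qquad\E|K|^2\asymp\chi_N^3e^{-\eps t_*/2}\asymp\chi_N^{\,3-\eps/(2\sigma)}.
\end{equation}

Condition on distinct clusters $K_1,K_2$ at time $t_*$. They can be joined later only by a chain of new edges which passes through distinct other clusters of time $t_*$. By (M), the expected number of such chains is at most
\[
|K_1||K_2|\,\|\Lambda\|_\infty\sum_{j\ge0}(2/3)^j\le Cu\,|K_1||K_2|/M^2 ,
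\]
with $u$ and $M$ evaluated at $t_*$. Lemma \ref{first}(b) gives $D_\infty\ge(1-Cu_0)D_{t_*}\ge D_{t_*}/2$. By Russo's formula,
\[
\chi_N'(\beta)=\sum_bJ(b)\,\E\bigl[|K||K(b)|;\,b\notin K\bigr]\ge J(e)D_\infty\ge c_*\chi_N^2e^{-\vartheta_+t_*}.
\]
Together with \eqref{final}, this is the lower bound on $\chi_N'$.

\emph{Newman's bound.} Let $n_{ab}$ be the Poisson number of edges between $a$ and $b$. Let $\Sigma$ be the sum of $n_{ab}-\beta J(a-b)$ over the unordered pairs which meet $K$. Differentiating the probability of each outcome of the exploration of $K$ gives $\beta\chi_N'=\E[|K|\Sigma]$. Exploring one pair at a time exhibits $\Sigma$ as the final value of a martingale, so that $\E\Sigma^2\le C\chi_N$. Hence $\chi_N'\le C(\chi_N\E|K|^2)^{1/2}$, and \eqref{final} completes the proof.
\end{proof}

Integrating \eqref{e:diff}, we obtain for $3/4\le\beta\le\beta'\le\beta_N$
\begin{align}
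\chi_N(\beta)^{-1/\gamma_-}-\chi_N(\beta')^{-1/\gamma_-}&\le C_*(\beta'-\beta),\label{int1}\\
\chi_N(\beta)^{-1/\gamma_+}-\chi_N(\beta')^{-1/\gamma_+}&\ge c_*(\beta'-\beta).\label{int2}
\end{align}

\begin{proof}[Proof of Theorem \ref{T1}]
Explore $K$ on the torus, and lift each tested edge to $\Z^d$, starting from the lift of its endpoint that has already been discovered. Different edges have different lifts. Hence $|K|$ on the torus is stochastically dominated by $|K|$ on $\Z^d$. On the other hand, the two graphs have the same law on the box $[-N/4,N/4]^d$. Thus every moment of $|K|$ on the torus converges to the corresponding moment on $\Z^d$.

If $\beta'<\beta_c$, then $\chi_N(\beta')\le\chi_\infty(\beta')<\infty$, so $\beta'\le\beta_N$ for large $N$. In particular $\beta_c\le11/10$, while $\beta_c\ge1/\sum_xJ(x)>3/4$. Let $N\to\infty$ in \eqref{int1} and \eqref{int2}, and then let $\beta'\uparrow\beta_c$. This gives \eqref{main}. The estimate \eqref{gap} is the limit of the last part of \eqref{e:diff}.
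\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We have just seen that $\liminf\beta_N\ge\beta_c$. Suppose that $\beta_c<\beta<\beta'\le\beta_N$ for infinitely many $N$. By \eqref{int2}, $\chi_N(\beta)$ is bounded along these $N$, which contradicts $\chi_\infty(\beta)=\infty$. Hence $\beta_N\to\beta_c$.

Put $\beta=\beta_N-b_N$. We always have $\E\,\mathcal C_1^2\le N^d\chi_N(\beta)$. In case (ii), \eqref{int2} with $\beta'=\beta_N$ gives $\chi_N(\beta)\le\max(5,C_*b_N^{-\gamma_+})=o(N^\sigma)$, and the claim follows.

In case (i), \eqref{int1} gives $\chi_N(\beta)\asymp N^\sigma$. This proves the tightness of $\mathcal C_1/N^{(d+\sigma)/2}$. By \eqref{final}, it also shows that $r_{t_*}\asymp N$, with constants which now depend on the bound in (i) as well. Fix $\eta\in(0,1)$ and take the time $t$ at which $r_t=\eta r_{t_*}$. Proposition \ref{flow} gives $M=v\chi^2\asymp(\eta N)^{(d+\sigma)/2}$.

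Let $Y$ be the number of vertices in clusters of size at least $M/2$ at this time. Since $\E[|K|^2;|K|\ge M/2]\ge m_2/2$, the Cauchy--Schwarz inequality gives
\[
\E Y\ge n\,m_2^2/(4m_4)\ge cn\chi/M .
\]
The BK inequality gives $\operatorname{Var}Y\le n\chi$. Therefore
\[
\PP(\mathcal C_1<M/2)\le\PP(Y=0)\le\frac{CM^2}{n\chi}=Cu\,(r_t/N)^d\le C\eta^d .
\]
As $\eta$ is arbitrary, the reciprocal is tight.
\end{proof}

It remains to prove Lemmas \ref{first} and \ref{second}.

\subsection{Basic properties of the deficit.}\label{Sdef}

\begin{Lemma}\label{def}
Let $S\subset V_N$ be deterministic.

{\rm(a)} $\dot H^S\le H^S\lambda\tau+\tau\lambda H^S$. In particular, $\frac d{dt}|H^S|\le2q|H^S|$.

{\rm(b)} Let $B=B^S(b)$, and let $W\ge0$ be an increasing function of sets. Then
\[
\E\bigl[W(B)\,(H^{S\cup B}-H^S)(x,z)\bigr]\le\E\bigl[W(K(b));\,x,z\in K(b)\bigr].
\]
\end{Lemma}

\begin{proof}
(a) The event which defines $H^S(x,z)$ can begin to hold only when an edge $ab$ joins two different clusters, with $x\leftrightarrow a$ and $b\leftrightarrow z$. Moreover, one of these two connections must be unable to avoid $S$. Condition on the cluster which contains that connection, and apply (M) to the other one.

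(b) Work in the graph with $S$ deleted. By (M),
\[
(H^{S\cup B}-H^S)(x,z)=\PP(x\leftrightarrow z)-\PP(x\leftrightarrow z\mid B)+\one\{x,z\in B\}.
\]
Multiply by $W(B)$ and take expectations. By the Harris inequality, the first two terms together give a nonpositive contribution. The last term increases when $S$ is restored.
\end{proof}

The next lemma bounds the deficit from below.

\begin{Lemma}\label{split}
At all times, $\sum_x\rho_1(x)\ge m_3/3$ and $\sum_x\rho_2(x)\ge m_4/5$.
\end{Lemma}

\begin{proof}
Let $p\in\{1,2\}$ and $j=p+3$. Take vertices $x_1,\dots,x_j$, not necessarily distinct. Let $E$ be the event that $x_3,\dots,x_j$ are connected, and let $F=\{x_1\leftrightarrow x_2\}$. By (M),
\[
\E\bigl[\one_E\,H^{K(x_3)}(x_1,x_2)\bigr]=\PP(E)\PP(F)-\PP(E\cap F,\ x_1\not\leftrightarrow x_3).
\]
If $E$ and $F$ occur in different clusters, they occur disjointly. By the BK inequality, the right side is therefore at least $\PP(E\circ F,\ x_1\leftrightarrow x_3)$. The sum of the left side over $x_1,\dots,x_j$ is $n\sum_x\rho_p(x)$.

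Suppose that all $j$ vertices are connected, and choose a tree which connects them. Call a pair of indices \emph{separable} if the path between the two corresponding vertices is edge-disjoint from the subtree spanned by the other vertices. There are at least two separable pairs. Indeed, the minimal such tree is a contraction of a binary tree with $j\ge4$ labelled leaves. A binary tree of this size has at least two pairs of leaves with a common neighbour, and contraction preserves edge-disjointness.

By symmetry in the indices, the sum of $\PP(E\circ F,\ x_1\leftrightarrow x_3)$ over all vertices is at least $2\binom j2^{-1}nm_{j-1}$. For $j=4$ and $j=5$ this is the claim.
\end{proof}

\subsection{Proof of Lemma \ref{first}.}\label{Sfirst}

\emph{One cluster.} By (M) and the Harris inequality,
\[
m_jm_{j'}-\E\bigl[|K|^{j+j'};\,b\in K\bigr]\le\E\bigl[|K|^j|K(b)|^{j'};\,b\notin K\bigr]\le m_jm_{j'} .
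\]
Insert this into \eqref{mp} and use \eqref{reg}. For $p\le12$ we get
\[
\dot m_p=\frac\ell2\sum_{j=1}^p\binom{p+1}jm_jm_{p+1-j}-\chi M^{p-1}\mathcal E_p,\qquad0\le\mathcal E_p\le Cu\mu_{p+2}.
\]
In particular $L_1+L_2\le Cu\mu_4$, and $\dot M/M=2q+O(u\mu_4)$. Hence, for $3\le p\le12$,
\begin{equation}\label{mu}
\dot\mu_p=-\bigl((p-2)q+O(u\mu_4)\bigr)\mu_p+\frac q2\sum_{j=2}^{p-1}\binom{p+1}j\mu_j\mu_{p+1-j}-\mathcal E_p .
\end{equation}
As long as the terms $O(u\mu_4)$ are at most $q/2$ in absolute value, induction on $p$ gives $\mu_p\le C$. For small $u_0$ these terms are then at most $q/4$. By continuity, the bounds hold at all regular times.

Now \eqref{mu} for $p=3,4$ reads
\[
\dot\mu_3=-q(\mu_3-3)+O(u),\qquad\dot\mu_4=-2q(\mu_4-15)+10q(\mu_3-3)+O(u).
\]
Since $q\ge1/7$, this proves (c).

\emph{The pair.} Put $S=K_1\cup K_2$ and
\[
\nu_{p,p'}=\frac{\E^*[|K_1|^p|K_2|^{p'}]}{DM^{p+p'-2}},\qquad h=\frac{\E^*[|K_1||K_2||H^S|]}{DM^2}.
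\]
Initially $\nu_{p,p'}=1$ and $h=2$. By \eqref{eqD} and \eqref{reg}, $L_*\le Cu(h+\nu_{2,2})$.

In upper bounds we may ignore the destruction of the pair. Clusters are attached to $K_i$ at a rate at most $\ell|K_i|$, and each is dominated by a copy of $K$. The attachments to $K_1$ therefore contribute at most
\[
\ell\sum_{j=1}^p\binom pjm_j\,\E^*\bigl[|K_1|^{p-j+1}|K_2|^{p'}\bigr]
\]
to the derivative of $\E^*[|K_1|^p|K_2|^{p'}]$, and similarly for $K_2$. For $p+p'\ge3$ this gives
\[
\dot\nu_{p,p'}\le-\bigl((p+p'-2)q-L_*-Cu\bigr)\nu_{p,p'}+C\max\nu_{j,j'},
\]
where the maximum is over $1\le j\le p$ and $1\le j'\le p'$ with $j+j'<p+p'$.

By Lemma \ref{def}(b), one attachment to $K_1$ increases $|K_1||K_2||H^S|$ in the mean by at most $|K_2|(\chi|H^S|+m_2|K_1|+m_3)$. By Lemma \ref{def}(a), the explicit dependence of $H^S$ on time contributes a relative rate of at most $2q$. Hence
\[
\dot h\le-(2q-L_*-Cu)h+C(1+\nu_{2,1}+\nu_{1,2}).
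\]
As long as $L_*+Cu\le q/2$, these inequalities bound $h$ and all $\nu_{p,p'}$ with $p,p'\le8$ by a constant. Then $L_*\le Cu$, and the same continuity argument applies. This proves (a) and (b).

\emph{Spatial estimates.} Let $\Theta=1-g(k)\in[0,2]$. Multiply \eqref{tau} by $1-\cos k\cdot x$ and sum over $x$. With \eqref{ell} this gives
\[
\frac d{dt}(\chi\Theta)\le\chi^2\bigl(\ell-\hat\lambda(k)g(k)^2\bigr)\le q\chi\bigl(2\Theta+Cr^2|k|^2\bigr).
\]
Thus $\dot\Theta\le(q+Cu)\Theta+Cr^2|k|^2$. Here $q+Cu\le1.95$, whereas $r^2$ grows at rate $2$. Hence $\Theta\le Cr^2|k|^2$.

For the pair let
\[
\Xi=\E^*\Bigl[|K_2|\sum_{x\in K_1}(1-\cos k\cdot x)+|K_1|\sum_{x\in K_2}(1-\cos k\cdot x)\Bigr].
\]
The attachments at a vertex $a\in K_i$ increase the sum over $K_i$ at a mean rate of at most
\[
q-\hat\lambda(k)\hat\tau(k)\cos k\cdot a\le q(1-\cos k\cdot a)+Cr^2|k|^2 .
\]
So $\dot\Xi\le2q\Xi+CDr^2|k|^2$. Since $\dot D\ge(2q-Cu)D$ and $\Xi_0\le C|k|^2$, we get $\Xi\le CDr^2|k|^2$. The bounds on $\xi_k$ in (d) follow by the Cauchy--Schwarz inequality.

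\emph{The quantities $I_j$.} Their upper bounds follow from \eqref{reg}. Let $\phi$ be the uniform distribution on the lattice cube $\{|x|\le c_1r\}$, where $c_1$ is a small constant. Since $\psi(0)>0$, we have $\lambda\ge c\ell\,\phi*\phi$. Hence
\[
I_4\ge cM^2\ell\,N^{-d}\sum_k\hat\phi(k)^2g(k)^4 .
\]
By (d), there are at least $c(N/r)^d$ frequencies at which both $\hat\phi$ and $g$ exceed $1/2$. Thus $I_4\ge cM^2\ell r^{-d}\ge cu$.\hfill$\Box$

\subsection{Branching process of blocks.}\label{Sbr}

Fix a regular time $t$, a number $T\in[0,t]$ and a number $\kappa\ge1$. Put $s=t-T$. Quantities without a time index refer to time $t$. We call the clusters at time $s$ \emph{blocks}.

By Lemma \ref{first}(a), the logarithmic derivative of $u$ is bounded. Therefore we can fix a constant $C_1\ge1$ such that every error of the form $e^{CT}\sup_{[s,t]}u$ arising below is $O(\zeta)$, where
\begin{equation}\label{zeta}
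\zeta=\kappa^2e^{-T/8}+e^{C_1T}u .
\end{equation}
Until the end of the proof we assume that $\zeta$ is smaller than a small constant, and we consider only frequencies with $|k|\le\kappa/r$.

Let $\Lambda=\int_s^t\lambda$. Integrating $\frac d{dt}\chi^{-1}=-\ell+L_1/\chi$ gives
\[
1-\hat\Lambda(0)\chi_s=(1+O(\zeta))\,\chi_s/\chi>0 .
\]
So we may define
\[
U=\sum_{j\ge0}(\Lambda\tau_s)^j,\qquad A=\hat U(0).
\]
By \eqref{reg}, $1/A=O(\zeta)$. By \eqref{eq12}, \eqref{eqD}, \eqref{e:vZ} and Lemma \ref{first}(a),
\begin{equation}\label{scales}
\chi=(1+O(\zeta))A\chi_s,\qquad M=(1+O(\zeta))A^2M_s,\qquad D=(1+O(\zeta))A^2D_s .
\end{equation}

As a function of $t$, the matrix $\tau_sU$ satisfies \eqref{tau} with equality, so $\tau\le\tau_sU$. In the same way, Lemma \ref{def}(a) gives
\begin{equation}\label{UHU}
H^S\le UH_s^SU\qquad\text{for every }S\subset V_N .
\end{equation}

By \eqref{scales}, $\|\tau_sU-\tau\|_1=O(\zeta)\chi$. Lemma \ref{first}(d) gives $\hat\tau_s(k)=(1+O(\zeta))\chi_s$. Since $\sigma<2$, \eqref{ell} gives $\hat\Lambda(0)-\hat\Lambda(k)\le C\kappa^2/\chi$. Therefore
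\begin{equation}\label{mult}
\hat U(k)/A=g(k)+O(\zeta),\qquad\hat\Lambda(k)\chi_s=1+O(\zeta).
\end{equation}

We now define a branching process whose individuals are subsets of $V_N$. Given an individual $B$, each pair $a\in B$, $b\in V_N$ independently produces a Poisson number of children with mean $\Lambda(a-b)$. Each such child is an independent copy of the block $K_s(b)$. The process is subcritical. Summing over all individuals, including the initial one, put
\[
\bar K=\sum_B\one_B,\qquad\bar H=\sum_B\one_B\otimes\one_B .
\]
We write $|\bar K|=\sum_x\bar K(x)$, and $\bar\E$ for expectations with respect to the branching process.

\begin{Lemma}\label{dom}
Let $W$ be a polynomial with nonnegative coefficients in the values of one, respectively two, functions on $V_N$.

{\rm(a)} If the initial individual is distributed as $K_s(0)$, then
\[
\E[W(K)H^K]\le\bar\E[W(\bar K)\,U\bar HU].
\]

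{\rm(b)} Condition on distinct blocks $K_s(0)$ and $K_s(e)$, with union $S_0$, and start independent branching processes from them. Then
\[
\E^*[W(K_1,K_2)H^{K_1\cup K_2}]\le\bar\E\bigl[W(\bar K_1,\bar K_2)\,U(H_s^{S_0}+\bar H_1+\bar H_2)U\bigr],
\]
and $\E^*[W(K_1,K_2)]\le\bar\E[W(\bar K_1,\bar K_2)]$.
\end{Lemma}

\begin{proof}
By \eqref{UHU}, it suffices to prove the matrix inequalities with $H_s$ in place of $H$ on the left and without the factors $U$ on the right. Fix an entry $(x,z)$.

For (a) we reveal $K$ block by block. A state consists of the explored set $S$ and a list of waiting vertices, with repetitions. Initially $S$ is empty and the list contains the origin. A step removes a vertex $b$ from the list and adds $B=B_s^S(b)$ to $S$. It then reveals the edges added during $(s,t]$ from $B$ to unexplored vertices, and puts their endpoints on the list. The list is eventually empty, and then $S=K$.

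To a state we attach the number
\[
\Phi=\bar\E\bigl[W(\one_S+\bar K')\,\bigl(H_s^S(x,z)+\bar H'(x,z)\bigr)\bigr].
\]
Here $\bar K'$ and $\bar H'$ are sums over independent branching processes, one started from a copy of $K_s(b)$ for each waiting vertex $b$.

Let $b$ be the next vertex, and give the initial individual of its process a fixed value $B$. Let $W_1(B)$ be the resulting mean of $W(\one_S+\bar K')$. Let $W_2(B)$ be the mean of the same variable multiplied by the contribution of all other individuals to $\bar H'(x,z)$. Both functions are nonnegative and increasing in $B$. We have
\[
\Phi=\E\bigl[W_1(K_s(b))\bigl(H_s^S(x,z)+\one\{x,z\in K_s(b)\}\bigr)+W_2(K_s(b))\bigr].
\]
The true step uses $B=B_s^S(b)$ and omits some of its children. So the mean of $\Phi$ after the step is at most
\[
\E\bigl[W_1(B)H_s^{S\cup B}(x,z)+W_2(B)\bigr].
\]
By Lemma \ref{def}(b) and (M), this is at most $\Phi$. Thus $\Phi$ is a nonnegative supermartingale. Its initial and final values give (a).

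For (b), start from $S=S_0$, with the endpoints of the new edges leaving $S_0$ on the list. Each waiting vertex and each new block inherits the label $1$ or $2$ of its parent. On the event $K_1\ne K_2$, the two labelled sets at the end are $K_1$ and $K_2$. The same supermartingale argument applies, and also with the factor containing $H$ replaced by $1$. The contributions of the initial individuals to $\bar H_1+\bar H_2$ only increase the bound.
\end{proof}

\subsection{Moments of the branching process.}\label{Smom}

Consider the additive variables
\[
X(k)=\sum_B\hat B(k),\qquad Q(k)=\frac1{M_s}\sum_B|B|\,\hat B(k).
\]
Let $P$ be a nonempty sublist of the list $(0,k,-k)$. For each entry $k_i$ of $P$, let $X_i$ be either $X(k_i)$ or $Q(k_i)$. Write $k_P$ for the sum of the entries, and define
\[
\nn(k_i)=g(k_i),\qquad\nn(P)=g(k_P)\sum_{\{P',P''\}}\nn(P')\nn(P'')\quad\text{if }|P|\ge2 ,
\]
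where the sum is over the partitions of $P$ into two nonempty parts. With $g=g(k)$ this gives
\begin{equation}\label{trees}
\nn(0)=1,\quad\nn(\pm k)=g,\quad\nn(0,\pm k)=\nn(k,-k)=g^2,\quad\nn(0,k,-k)=g^2+2g^3 .
\end{equation}

\begin{Lemma}\label{mom}
{\rm(a)} For the process started from $K_s(0)$,
\[
\mm_P:=\bar\E\prod_{i\in P}X_i=\chi M^{|P|-1}\bigl(\nn(P)+O(\zeta)\bigr).
\]

{\rm(b)} Let $P_1,P_2$ be two such lists, each with one or two entries. For the two processes of Lemma \ref{dom}{\rm(b)},
\[
\E^*_s\,\bar\E\Bigl[\prod_{i\in P_1}X_i^{(1)}\prod_{i\in P_2}X_i^{(2)}\Bigr]=DM^{|P_1|+|P_2|-2}\bigl(\nn(P_1)\nn(P_2)+O(\zeta)\bigr).
\]
\end{Lemma}

\begin{proof}
Let $\phi_i(B)$ be the contribution of the individual $B$ to $X_i$, and put $\langle B\rangle=1+|B|/M_s$. Thus $|\phi_i(B)|\le|B|\langle B\rangle$. Given the initial individual $B$, its descendants contribute a compound Poisson vector. The joint cumulant of this vector over $P'\subset P$ is $\hat B(k_{P'})\hat\Lambda(k_{P'})\mm_{P'}$. Therefore
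\begin{equation}\label{cum}
\bar\E\Bigl[\prod_{i\in P}X_i\,\Big|\,B\Bigr]=\sum_\pi\prod_{P'\in\pi}c_{P'}(B),
\end{equation}
where $\pi$ runs over the partitions of $P$. Here $c_{P'}(B)=\hat B(k_{P'})\hat\Lambda(k_{P'})\mm_{P'}$, with $\phi_i(B)$ added when $P'=\{i\}$.

We have $(r_s|k|)^{1/2}\le\zeta$ and $\xi_k(B)\le2|B|$. By Lemma \ref{first}(b),(d) and the Cauchy--Schwarz inequality,
\begin{equation}\label{point}
\E_s\bigl[\xi_k(K)\langle K\rangle^5\bigr]\le C\zeta\chi_s,\qquad
\E_s^*\bigl[\xi_k(K_1)|K_2|\langle K_1\rangle^3\langle K_2\rangle^3\bigr]\le C\zeta D_s ,
\end{equation}
and the same holds with $K_1$ and $K_2$ exchanged.

(a) Take expectations in \eqref{cum}. The partition with one part contributes $\hat\tau_s(k_P)\hat\Lambda(k_P)\mm_P$, and in addition $\E_s\phi_i(K)$ when $P=\{i\}$. For a single entry we get
\[
\mm_{\{i\}}=\hat U(k_i)\,\E_s\phi_i(K).
\]
By \eqref{point}, $\E_s\phi_i(K)=(1+O(\zeta))\chi_s$ for both types of variable. The claim follows from \eqref{scales} and \eqref{mult}.

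For $|P|\ge2$ we get
\[
\mm_P=\hat U(k_P)\sum_{|\pi|\ge2}\E_s\prod_{P'\in\pi}c_{P'}(K).
\]
Whenever (a) is known for $P'$, \eqref{scales} and \eqref{mult} give
\begin{equation}\label{cP}
c_{P'}(B)=AM^{|P'|-1}\Bigl(|B|\,\nn(P')+O\bigl(\xi_k(B)+\zeta|B|\langle B\rangle\bigr)\Bigr).
\end{equation}
Argue by induction on $|P|$. By \eqref{point} and \eqref{scales}, a partition with $j\in\{2,3\}$ parts contributes
\[
\chi M^{|P|-1}A^{2-j}\Bigl(g(k_P)\,\mu_j(s)\prod_{P'\in\pi}\nn(P')+O(\zeta)\Bigr)
\]
to $\mm_P$. Since $\mu_2=1$ and $1/A=O(\zeta)$, this is the recursion which defines $\nn$.

(b) Insert \eqref{cP} into \eqref{cum}. For $|P|=2$, the partition with two parts contributes at most $CA^2|B|^2\langle B\rangle^2\le CAM\cdot A^{-1}|B|\langle B\rangle^3$. Thus, for $|P|\le2$,
\[
\bar\E\Bigl[\prod_{i\in P}X_i\,\Big|\,B\Bigr]=AM^{|P|-1}\Bigl(|B|\,\nn(P)+O\bigl((\xi_k(B)+\zeta|B|)\langle B\rangle^3\bigr)\Bigr).
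\]
Multiply the two expressions for the independent processes and apply $\E_s^*$. The claim follows from \eqref{point}, Lemma \ref{first}(b) and \eqref{scales}.
\end{proof}

\subsection{Proof of Lemma \ref{second}.}\label{Ssecond}

We first find the Fourier transforms of $\rho_1$, $\rho_2$ and of a majorant of $\rho_*$, and then return to sums against $\lambda$.

\emph{One cluster.} By Lemma \ref{dom}(a), $\rho_p\le\bar\rho_p$ pointwise, where
\[
\bar\rho_p(x)=\bar\E\Bigl[|\bar K|^{p-1}\sum_a\bar K(a)\,(U\bar HU\one)(a-x)\Bigr].
\]
We have $U\bar HU\one=A\,U\sum_B|B|\one_B$. By \eqref{scales} and \eqref{mult}, the Fourier transform of this function at $-k$ is
\begin{equation}\label{response}
AM_s\hat U(k)\,Q(-k)=M\bigl(g(k)+O(\zeta)\bigr)Q(-k).
\end{equation}
Lemma \ref{mom}(a) and \eqref{trees} give
\begin{equation}\label{rhohat}
\widehat{\bar\rho}_1(k)=m_1M^2\bigl(g^3+O(\zeta)\bigr),\qquad
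\widehat{\bar\rho}_2(k)=m_2M^2\bigl(g^3+2g^4+O(\zeta)\bigr).
\end{equation}
At $k=0$ this says that the total masses of $\bar\rho_1$ and $\bar\rho_2$ are $(1+O(\zeta))m_1M^2$ and $(3+O(\zeta))m_2M^2$. On the other hand, Lemma \ref{split} and Lemma \ref{first}(c) give
\[
\sum_x\rho_1(x)\ge\frac{\mu_3}3\,m_1M^2\ge(1-C\zeta)m_1M^2,\qquad
\sum_x\rho_2(x)\ge\frac{\mu_4}5\,m_2M^2\ge(3-C\zeta)m_2M^2 .
\]
Since $\rho_p\le\bar\rho_p$, it follows that $\|\bar\rho_p-\rho_p\|_1=O(\zeta)m_pM^2$. So \eqref{rhohat} holds for $\rho_1$ and $\rho_2$ themselves.

\emph{The pair.} Apply Lemma \ref{dom}(b) to each of the three terms of $\rho_*$, and average over the blocks at time $s$. This gives a pointwise majorant $\bar\rho_*$.

The part of $\bar\rho_*$ which contains $H_s^{S_0}$ is nonnegative. Since $\bar\E|\bar K_i|$ is $A$ times the size of the initial individual, the total mass of this part is
\[
2A^4\,\E_s^*\bigl[|K_1||K_2||H_s^{S_0}|\bigr]\le CA^4D_sM_s^2=O(\zeta)DM^2 .
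\]
Here we used Lemma \ref{first}(b) and \eqref{scales}.

By \eqref{response} and Lemma \ref{mom}(b), the rest of the first term has Fourier transform
\begin{align*}
&M(g+O(\zeta))\,\E_s^*\bar\E\Bigl[X^{(2)}(0)X^{(1)}(k)\bigl(Q^{(1)}(-k)+Q^{(2)}(-k)\bigr)\Bigr]\\
&\qquad=DM^2\Bigl(g\,\nn(k,-k)\,\nn(0)+g\,\nn(k)\,\nn(0,-k)+O(\zeta)\Bigr)=DM^2\bigl(g^3+g^4+O(\zeta)\bigr).
\end{align*}
The second term gives the same value. The third gives
\[
\E_s^*\bar\E\bigl[X^{(1)}(0)X^{(1)}(k)X^{(2)}(0)X^{(2)}(-k)\bigr]=DM^2\bigl(g^4+O(\zeta)\bigr).
\]
Altogether,
\begin{equation}\label{rhostar}
\widehat{\bar\rho}_*(k)=DM^2\bigl(2g^3+3g^4+O(\zeta)\bigr).
\end{equation}

\emph{Sums against $\lambda$.} Regard $\psi(\cdot/r)$ as a Lipschitz function on the continuous torus of side $N$. Convolve it with the product Fej\'er kernel of degree $\lfloor\kappa N/(2\pi r)\rfloor$. The result differs from $\psi(\cdot/r)$ by at most $C\kappa^{-1/2}$ everywhere. It is a trigonometric polynomial with at most $C(\kappa N/r)^d$ frequencies, all with $|k|\le\kappa/r$, and its coefficients are bounded by $(r/N)^d$.

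Consequently, if $\|f\|_1\le C$ and $\hat f(k)=O(\zeta)$ for $|k|\le\kappa/r$, then by \eqref{reg}
\[
M^2\Bigl|\sum_x\lambda(x)f(x)\Bigr|\le Cu\bigl(\kappa^{-1/2}+\kappa^d\zeta\bigr).
\]
The Fourier transform of $(\tau/\chi)^{*j}$ is $g^j$. We apply the last bound to the differences between $\rho_1/(m_1M^2)$, $\rho_2/(m_2M^2)$, $\bar\rho_*/(DM^2)$ and the corresponding combinations of $(\tau/\chi)^{*3}$ and $(\tau/\chi)^{*4}$. By \eqref{rhohat} and \eqref{rhostar}, the three assertions of Lemma \ref{second} hold with
\[
\mathcal R=Cu\bigl(\kappa^{-1/2}+\kappa^d\zeta\bigr).
\]
If $\zeta$ is not small, they hold with this $\mathcal R$ as well, by Lemma \ref{first}(a),(e).

Finally, choose
\[
T=\min\Bigl\{t,\ \frac{\log(1/u)}{2C_1}\Bigr\},\qquad\kappa=\exp\Bigl(\frac{T}{16(d+2)}\Bigr).
\]
By \eqref{zeta},
\[
\kappa^{-1/2}+\kappa^d\zeta\le2e^{-cT}+u^{1/4}\le C(u^\omega+e^{-\omega t})
\]
for some $\omega>0$. This proves Lemma \ref{second}, and with it Theorems \ref{T1} and \ref{T2}.\hfill$\Box$

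\end{document}
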